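\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\compl}[1]{\mathcal{C}(#1)}
\newcommand{\md}{\mathrm{md}}

\title{Lower Bounds on the Complexity of Polynomial Transforms\\ with Unrestricted Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that evaluating or interpolating a polynomial at $n$ fixed nodes can
require $\Omega(n\log n/\log\log n)$ arithmetic operations, in circuits of
arbitrary depth with arbitrary complex constants. The bound holds for the
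discrete Laguerre and Hermite transforms, for the zeros of $X^n-X-1$, for
generic nodes, and for almost all integer nodes with $\log^2 n$ bits. It removes
the depth restriction from a bound of Shoup and Smolensky, and it separates
these transforms from the Discrete Fourier Transform. The proof combines the
minors of Morgenstern's method with the action of a Galois group. It bounds the
number of multiplications by irrational constants, and for this number it is
optimal up to a factor $O(\log\log n)$. We also obtain a threshold for an
explicit bilinear map with coefficients $0$ and $1$. Multiplication modulo
$X^n-X-1$ has bilinear circuits of size $O(n(\log n)^{1-\delta})$ with $2n-1$
products, but it needs size $\Omega(n\log n/\log\log n)$ with $(2-\epsilon)n$
products.
\end{abstract}

\noindent\textbf{Keywords:} algebraic complexity, linear circuits, lower bounds,
Vandermonde matrices, Galois groups.

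\section{Introduction}

It is a basic question of algebraic complexity theory whether the logarithmic
factors in fast polynomial arithmetic are necessary. For circuits whose
constants have bounded absolute value, much is known. Morgenstern~\cite{mor73}
followed the growth of minors along a computation and concluded that the
Discrete Fourier Transform (DFT) needs $\Omega(n\log n)$ such operations.
Chazelle~\cite{cha98} gave a spectral version of this argument, and
Raz~\cite{raz02} treated matrix multiplication. B\"urgisser and
Lotz~\cite{bl03} proved optimal bounds of order $n\log n$ for the
multiplication and the division of polynomials.

The problem behind this work, studied by Valiant~\cite{val77}, is to obtain
such bounds for the DFT and its relatives with no restriction on the constants.
For the DFT itself, the order $n\log n$ has turned out to be wrong.
OpenAI~\cite{oai26a} constructed circuits of size
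$O(n(\log n)^{1-\delta})$ with $\delta=10^{-13}$. In subsequent work, described
in~\cite[Section~1.1]{tom26}, the upper bound was lowered to
$n(\log n)^{1/2+o(1)}$, and a lower bound $\Omega(n\sqrt{\log n})$ was derived
from the preprint~\cite{oai26b} on the asymptotic spectrum of tensors.
Tomar~\cite{tom26} obtains the same two bounds for Kronecker powers of
invertible nonmonomial matrices. One may therefore ask whether any of the
classical fast transforms needs close to $n\log n$ operations once all
constants are allowed.

The natural candidates are the \emph{polynomial transforms}, which evaluate a
polynomial of degree less than $n$ at $n$ fixed nodes. The polynomial may be
given in the monomial basis or in a basis of orthogonal polynomials. In both
cases $O(n\log^2n)$ operations suffice~\cite{bm74,dhr97}. If the nodes are part
of the input, Strassen's degree bound~\cite{str73} gives $\Omega(n\log n)$. For
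fixed nodes the map is linear, and the degree bound gives nothing. Shoup and
Smolensky~\cite{ss97} proved that, for suitable fixed nodes, circuits of depth
$d$ have size
\[
  \Omega\Big(\frac{n\log n}{\log(2+d/\log n)}\Big).
\]
This is only linear when $d$ is a power of $n$. For unrestricted depth we know
of no earlier superlinear bound, apart from the bound $\Omega(n\sqrt{\log n})$
that Vandermonde matrices inherit from the DFT.

Our main result (Theorem~\ref{main}) has no restriction on the depth or on the
constants. Suppose that the nodes are the zeros of a rational polynomial with
Galois group $G$. Then every linear circuit for the transform contains at least
\[
  (1-o(1))\,\frac{\log|G|}{\log\log n}
\]
multiplications by irrational numbers. By theorems of Schur, this is of order
$n\log n/\log\log n$ for the discrete Laguerre and Hermite transforms. It has
the same order for the zeros of $X^n-X-1$. Evaluation at these zeros is
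therefore asymptotically harder than evaluation at the zeros of $X^n-1$.
Since $O(n\log n)$ irrational multiplications always suffice
(Proposition~\ref{pro:upper}), the bound is optimal for this count up to a
factor $O(\log\log n)$.

The proof starts from the idea in~\cite{ss97} of measuring the dimension over
$\Q$ of the space spanned by products of matrix entries. The use of algebraic
conjugates for lower bounds goes back to Heintz and Sieveking~\cite{hs80}; see
also~\cite[Chapter~9]{bcs97}. These methods give nearly quadratic bounds for
matrices with $n^2$ unrelated irrational entries. For a polynomial transform
they stop at a linear bound. One needs products of about $n$ entries to reach
dimension $n!$, and such a product may have degree $n$ in every constant of the
circuit.

We replace entries by minors. A minor of any order has degree at most one in
each constant, so the products of $t$ minors span a space of dimension at most
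$(t+1)^s$ if there are $s$ irrational constants
(Proposition~\ref{pro:md}). On the other hand, about $\log n$ minors identify a
permutation matrix, one for each binary digit of the row index
(Lemma~\ref{le:sep}). The Galois conjugates of a polynomial transform differ by
permutations of the rows, and so $t\approx\log n$ already gives dimension $|G|$.

The same argument applies to generic nodes, to Cauchy matrices, and to
simultaneous division with remainder. It also yields a trade-off between the
size and the number of products of bilinear circuits for multiplication modulo
$X^n-X-1$ (Theorem~\ref{th:bilinear}). Finally, the Galois group can be replaced
by a counting argument. This proves the lower bound for almost all tuples of
integer nodes with $\log^2n$ bits, and over all fields with at least
$n^{\log n}$ elements (Theorem~\ref{th:grid}).

Two questions remain open. We do not know whether the factor $\log\log n$ can
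be removed. Moreover, our explicit hard matrices have irrational algebraic
entries, as the DFT does, and the method does not exhibit a hard matrix with
small integer entries.

\subsection{Organization of the paper}

Section~\ref{se:prelim} fixes the model and collects the facts about Galois
groups that we need. In Section~\ref{se:md} we define the minor dimension of a
matrix and show that it bounds the complexity from below.
Section~\ref{se:main} is devoted to the main theorem and to the corresponding
upper bound. The applications to evaluation, division and multiplication follow
in Section~\ref{se:appl}. Section~\ref{se:grid} treats nodes from a finite set.

\section{Preliminaries}\label{se:prelim}

Throughout, $K$ is an algebraically closed field and $k$ is a subfield. The
main case is $K=\C$, $k=\Q$. Logarithms have base~$2$, and $[n]=\{1,\dots,n\}$.

\subsection{The model of computation}

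We use the straight-line programs of~\cite[Chapters~4 and~13]{bcs97}.

\begin{definition}
A \emph{linear circuit} over $K$ starts from the linear forms
$0,X_1,\dots,X_n$. Each instruction adds or subtracts two available forms, or
multiplies one of them by a constant from $K$. The \emph{size} is the number of
instructions. The circuit \emph{computes} $A\in K^{m\times n}$ if $m$
designated forms are the components of $AX$. The \emph{complexity} $\compl{A}$
is the least size of such a circuit.

A multiplication is \emph{irrational} over $k$ if its constant is not in $k$.
We write $\mu_k(A)$ for the least number of irrational multiplications in a
linear circuit for $A$.
\end{definition}

Thus $\mu_k$ allows all $k$-linear operations free of charge, as in Winograd's
work on the DFT~\cite{win80}. We have
\begin{equation}\label{eq:mu}
 \mu_k(A)\le\compl{A},\qquad
 \mu_k(AB)\le\mu_k(A)+\mu_k(B),\qquad
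 \mu_k(A)\le\#\{(i,j): A_{ij}\notin k\}.
\end{equation}
It is convenient to separate a circuit from its irrational constants.

\begin{definition}
A \emph{network} over $k$ with $s$ parameters is a linear circuit in which $s$
multiplications carry indeterminates $T_1,\dots,T_s$, each used exactly once,
and all other constants lie in $k$. It computes a matrix $N(T)$ over
$k[T_1,\dots,T_s]$. It \emph{realizes} $A$ if $A=N(\tau)$ for some
$\tau\in K^s$.
\end{definition}

Every matrix $A$ is realized by a network over $k$ with $\mu_k(A)$ parameters.
The following standard lemma shows that lower bounds on $\compl{A}$ apply to
all arithmetic circuits.

\begin{lemma}\label{le:linearize}
If a straight-line program with $S$ operations $+,-,*,/$ and arbitrary
constants from $K$ computes the components of $AX$, then $\compl{A}\le3S$.
\end{lemma}

\begin{proof}
Choose a point of $K^n$ at which all intermediate rational functions are
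defined and no divisor vanishes. At this point the differential of each result
is a linear combination of the differentials of its two operands, which takes
three linear instructions. The differentials of the outputs are the rows
of~$A$.
\end{proof}

A \emph{bilinear circuit} is understood as in~\cite{bl03}. Two linear circuits
compute forms $u_\rho$ in the first argument and forms $v_\rho$ in the second.
Then the \emph{products} $u_1v_1,\dots,u_rv_r$ are formed, and a third linear
circuit combines them. We put no bound on the constants.

\subsection{Polynomial transforms and Galois groups}\label{se:galois}

Let $f\in k[X]$ have degree $n$ and distinct zeros $x_1,\dots,x_n\in K$. We
regard the Galois group $G$ of $f$ over $k$ as a subgroup of $S_n$, so that
$\sigma(x_i)=x_{\sigma(i)}$. Each $\sigma\in G$ extends to an automorphism of
$K$: extend it to the algebraic closure of $k$, let it fix a transcendence
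basis, and extend it again. We fix one such extension and apply it to matrices
entry by entry.

\begin{definition}
A \emph{polynomial transform} for $f$ over $k$ is a matrix
\[
  A=\big(c_i\,p_j(x_i)\big)_{1\le i\le n,\ 0\le j<n},
\]
where $p_0,\dots,p_{n-1}\in k[X]$ form a basis of the polynomials of degree
less than $n$, and $c_1,\dots,c_n\in K$ are nonzero.
\end{definition}

The matrix $A$ is invertible, and $A^{-1}$ performs interpolation. For
$f=X^n-1$, $p_j=X^j$ and $c_i=1$ we obtain the DFT, whose Galois group over
$\Q$ has at most $n$ elements. Let
\[
 L_j=\sum_{l=0}^j\binom jl\frac{(-X)^l}{l!},\qquad
 H_j=(-1)^je^{X^2}\frac{d^j}{dX^j}e^{-X^2}
\]
be the Laguerre and Hermite polynomials. The choice $f=L_n$, $p_j=L_j$ gives
the \emph{discrete Laguerre transform}, and $f=H_n$, $p_j=H_j$ gives the
\emph{discrete Hermite transform}. Their nodes are those of the corresponding
Gauss quadrature rules. We use the following published results.

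\begin{theorem}\label{th:groups}
The following hold over $\Q$.
\begin{enumerate}
\item \textup{(Schur~\cite{sch30})} The Galois group of $L_n$ is $S_n$.
\item \textup{(Schur~\cite{sch31})} Write $H_n(X)=X^{n-2m}Q_n(X^2)$ with
$m=\lfloor n/2\rfloor$. For $m>12$ the Galois group of $Q_n$ is $S_m$.
\item \textup{(Osada~\cite{osa87})} For $n\ge2$ the Galois group of
$X^n-X-1$ is $S_n$.
\end{enumerate}
\end{theorem}

\section{The minor dimension bound}\label{se:md}

Morgenstern's argument controls the absolute values of the minors of a matrix.
The argument of Shoup and Smolensky controls the linear span of products of its
entries. The next definition combines the two.

By a \emph{minor} of $A\in K^{m\times n}$ we mean a determinant $\det A_{I,J}$
with $I\subseteq[m]$, $J\subseteq[n]$ and $|I|=|J|$. All orders are allowed,
and the empty minor is~$1$.

\begin{definition}
For $t\ge1$ let $W_t(A)\subseteq K$ be the $k$-linear span of all products of
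$t$ minors of~$A$. The \emph{$t$-th minor dimension} of $A$ is
$\md_t(A):=\dim_kW_t(A)$.
\end{definition}

Transposition preserves the set of minors. If $A$ is invertible, Jacobi's
identity
\begin{equation}\label{eq:jacobi}
  \det(A^{-1})_{I,J}=\pm\det A_{[n]\setminus J,\,[n]\setminus I}\,/\det A
\end{equation}
shows that $W_t(A^{-1})=(\det A)^{-t}\,W_t(A)$. Hence
\begin{equation}\label{eq:inv}
  \md_t(A)=\md_t(A^{\top})=\md_t(A^{-1}).
\end{equation}

The next lemma is also a consequence of Lindstr\"om's expansion of minors into
systems of disjoint paths~\cite{lin73}.

\begin{lemma}\label{le:affine}
Every minor of the matrix $N(T)$ computed by a network has degree at most one
in each parameter.
\end{lemma}

\begin{proof}
Fix $i$, and let $v^{\top}X$ be the form that is multiplied by $T_i$. It is
computed before the only use of $T_i$, so $v$ does not depend on $T_i$. If we
replace the result of this multiplication by a new input $Y$, the outputs
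become $N_0X+uY$, where $N_0$ and $u$ do not depend on $T_i$. Therefore
\[
  N(T)=N_0+T_i\,uv^{\top}.
\]
Expand a minor by linearity in its columns. A term that takes two or more
columns from $T_i\,uv^{\top}$ vanishes, because these columns are proportional.
\end{proof}

We call the following inequality the \emph{minor dimension bound}.

\begin{proposition}\label{pro:md}
For all $A\in K^{m\times n}$ and $t\ge1$,
\[
  \compl{A}\ \ge\ \mu_k(A)\ \ge\ \frac{\log\md_t(A)}{\log(t+1)}.
\]
\end{proposition}

\begin{proof}
Write $A=N(\tau)$ for a network over $k$ with $s=\mu_k(A)$ parameters. By
Lemma~\ref{le:affine}, a product of $t$ minors of $N(T)$ is a polynomial over
$k$ of degree at most $t$ in each parameter. So $W_t(A)$ lies in the $k$-span
of the $(t+1)^s$ elements $\tau_1^{e_1}\cdots\tau_s^{e_s}$ with
$0\le e_i\le t$.
\end{proof}

\begin{remark}
The inequality $\md_t(A)\le(t+1)^s$ still holds if $A$ only lies in the Zariski
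closure of the set of matrices realized by the network. Indeed, a $k$-linear
relation among products of minors of $N(T)$ is valid on this closure. The bound
therefore applies to border complexity as well.
\end{remark}

\section{A lower bound on polynomial transforms}\label{se:main}

For $q\ge1$ we put
\[
  t(q):=\lceil\log(q+1)\rceil,\qquad \lambda(q):=\log\big(t(q)+1\big).
\]
Thus $t(q)$ is the number of binary digits of $q$, and
$\lambda(q)=\log\log q+o(1)$.

\begin{theorem}\label{main}
Let $f\in k[X]$ be separable of degree $n$ with Galois group $G$ over $k$, and
let $A$ be a polynomial transform for $f$ over $k$. Then
\[
  \compl{A}\ \ge\ \mu_k(A)\ \ge\ \frac{\log|G|}{\lambda(n)}.
\]
The same holds for $A^{\top}$ and $A^{-1}$.
\end{theorem}

\subsection{Separating matrices by few minors}

We say that $M_1,\dots,M_r\in K^{m\times n}$ are \emph{$t$-separated} if there
are polynomial functions $F_1,\dots,F_r$ on $K^{m\times n}$, each a product of
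$t$ minors, such that
\[
  F_i(M_j)\ne0\quad\Longleftrightarrow\quad i=j.
\]

Fix a partition of $[m]$ into nonempty blocks $R_1,\dots,R_q$. A
\emph{pattern} is a tuple $(Z_1,\dots,Z_q)$ of pairwise disjoint subsets of
$[n]$ with $|Z_b|=|R_b|$. A matrix $M$ \emph{has} this pattern if, for every
$b$, the submatrix $M_{R_b,Z_b}$ is invertible and the rows in $R_b$ vanish
outside the columns $Z_b$.

\begin{lemma}\label{le:sep}
Matrices that have pairwise different patterns are $t(q)$-separated.
\end{lemma}

\begin{proof}
Let $t=t(q)$. For $j\in[t]$ let $B_j$ be the set of those $b\in[q]$ whose
$j$-th binary digit is~$1$. For a pattern $Z$ define
\[
  I_j=\bigcup_{b\in B_j}R_b,\qquad
  J_j(Z)=\bigcup_{b\in B_j}Z_b,\qquad
  F_Z(M)=\prod_{j=1}^t\det M_{I_j,\,J_j(Z)}.
\]
Suppose that $M$ has pattern $Z'$. Its rows in $I_j$ vanish outside the columns
$J_j(Z')$, and $|J_j(Z)|=|J_j(Z')|=|I_j|$. If $J_j(Z)\ne J_j(Z')$, the $j$-th
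submatrix therefore has a zero column. If $J_j(Z)=J_j(Z')$, it is block
diagonal with invertible blocks, up to the order of rows and columns. Hence
$F_Z(M)\ne0$ if and only if $J_j(Z)=J_j(Z')$ for all $j$.

These sets determine the pattern: a column belongs to $Z_b$ exactly when the
indices $j$ for which it lies in $J_j(Z)$ are the positions of the digits $1$
of $b$. So $F_Z(M)\ne0$ if and only if $Z=Z'$.
\end{proof}

\begin{remark}
Suppose that a network with $s$ parameters realizes all $n\times n$ permutation
matrices. By Lemma~\ref{le:sep} with blocks of size one, the $n!$ polynomials
$F_Z(N(T))$ are linearly independent. By Lemma~\ref{le:affine} it follows that
$s\ge\log(n!)/\lambda(n)$. Up to the factor $\lambda(n)$, this extends
Shannon's bound for switching networks~\cite{sha50} from two-state switches to
adjustable gains in an arbitrary field.
\end{remark}

Separation of the conjugates of a matrix forces a large minor dimension. It
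matters that the matrix $B$ below need not have entries in $k$.

\begin{lemma}\label{le:conj}
Let $A\in K^{m\times n}$ and $B\in K^{n\times n}$, and let
$\sigma_1,\dots,\sigma_r$ be automorphisms of $K$ that fix $k$ pointwise. If
$\sigma_1(A)B,\dots,\sigma_r(A)B$ are $t$-separated, then $\md_t(A)\ge r$.
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_h$ be a $k$-basis of $W_t(A)$. Let $U\subseteq K^r$ be the
$K$-span of the $h$ vectors $(\sigma_j(w_l))_{1\le j\le r}$, where $l\in[h]$.
If $F$ is a product of $t$ minors, then $F(A)=\sum_l\gamma_lw_l$ with
$\gamma_l\in k$. Since $F$ has integer coefficients,
\[
  F(\sigma_j(A))=\sigma_j(F(A))=\sum_l\gamma_l\,\sigma_j(w_l).
\]
Thus $(F(\sigma_j(A)))_j\in U$. The same is then true for every $K$-linear
combination $F$ of such products.

Let $F_1,\dots,F_r$ be the separating functions. By the Binet--Cauchy formula
\[
  \det(MB)_{I,J}=\sum_{|L|=|I|}\det M_{I,L}\,\det B_{L,J},
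\]
the function $M\mapsto F_i(MB)$ is a $K$-linear combination of products of $t$
minors of $M$. Hence $U$ contains $(F_i(\sigma_j(A)B))_j$, which is a nonzero
multiple of the $i$-th unit vector. We conclude that $U=K^r$ and $h\ge r$.
\end{proof}

\subsection{Proof of the main result}

We treat residues modulo factors of $f$ of any degree, since this will be
needed in Section~\ref{se:appl}. Let $f$ and $G$ be as in Theorem~\ref{main}.
Let $g_1,\dots,g_q\in K[X]$ be pairwise coprime, monic, nonconstant divisors of
$f$. A \emph{residue matrix} for $(g_1,\dots,g_q)$ is a matrix of the map
\[
  p\longmapsto(p\bmod g_1,\dots,p\bmod g_q),\qquad \deg p<n,
\]
with respect to a basis $p_0,\dots,p_{n-1}\in k[X]$ of the source and arbitrary
$K$-bases of the spaces $K[X]/(g_b)$.

\begin{lemma}\label{le:residue}
If $A$ is a residue matrix for $(g_1,\dots,g_q)$, then $\md_{t(q)}(A)$ is at
least the cardinality of the $G$-orbit of the ordered tuple $(g_1,\dots,g_q)$.
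\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
A polynomial transform is a residue matrix for $(X-x_1,\dots,X-x_n)$, where the
factors $c_i$ correspond to the choice of bases in the one-dimensional spaces
$K[X]/(X-x_i)$. Only the identity of $G$ fixes this tuple.
Lemma~\ref{le:residue} gives $\md_{t(n)}(A)\ge|G|$, and by~\eqref{eq:inv} the
same holds for $A^{\top}$ and $A^{-1}$. Now apply Proposition~\ref{pro:md} with
$t=t(n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:residue}]
Let $V=(p_j(x_i))_{i,j}$, and for $Z\subseteq[n]$ let $V_Z$ consist of the rows
of $V$ indexed by $Z$. Put $Z_b=\{i:g_b(x_i)=0\}$. Let $R_b$ be the set of rows
of $A$ that belong to $g_b$, and let $A_b$ be the corresponding submatrix.

The zeros of $g_b$ are simple, so evaluation at them is an isomorphism
$K[X]/(g_b)\to K^{Z_b}$. Hence $A_b=E_bV_{Z_b}$ with an invertible matrix
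$E_b$. Let $\sigma\in G$. Since the $p_j$ have coefficients in $k$, the
automorphism $\sigma$ maps row $i$ of $V$ to row $\sigma(i)$ of $V$. It follows
that
\[
  \sigma(A_b)=E_{b,\sigma}\,V_{\sigma(Z_b)},
\]
where $E_{b,\sigma}$ is $\sigma(E_b)$ with its columns permuted, and so is
invertible.

The matrix $V_ZV^{-1}$ consists of the rows of the identity matrix indexed by
$Z$. Therefore $\sigma(A)V^{-1}$ has the pattern
$(\sigma(Z_1),\dots,\sigma(Z_q))$. Two elements of $G$ give the same pattern
exactly when they have the same effect on $(g_1,\dots,g_q)$. Choose one
$\sigma$ for each element of the orbit. The resulting matrices
$\sigma(A)V^{-1}$ are $t(q)$-separated by Lemma~\ref{le:sep}, and
Lemma~\ref{le:conj} with $B=V^{-1}$ proves the claim.
\end{proof}

\subsection{An upper bound}

The remainder tree of Borodin and Moenck~\cite{bm74} shows that, for $G=S_n$,
the bound on $\mu_k$ in Theorem~\ref{main} is within a factor $O(\log\log n)$
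of the truth.

\begin{proposition}\label{pro:upper}
Let $k$ be infinite. If $A$ is a residue matrix for $(g_1,\dots,g_q)$ with
monomial bases in the spaces $K[X]/(g_b)$, then $\mu_k(A)=O(n\log(q+1))$.
Every polynomial transform $A$ satisfies $\mu_k(A)=O(n\log n)$.
\end{proposition}

\begin{proof}
Consider multiplication by a fixed polynomial over $K$, where the product has
degree less than $2d$. Evaluate the input at $2d$ points of $k$, multiply by
the values of the fixed polynomial, and interpolate. This takes at most $2d$
irrational multiplications.

The remainder of a polynomial of degree less than $d$ modulo a fixed monic $g$
with $\deg g\le d$ is obtained from two such multiplications. The first, by a
truncated reciprocal of the reversal of $g$, gives the reversed quotient. The
second multiplies the quotient by $g$. All other steps are $k$-linear, so the
cost is at most $4d$.

Place $g_1,\dots,g_q$ at the leaves of a binary tree of depth
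$\lceil\log q\rceil$, and label each vertex with the product of the leaves
below it. Convert the input to the monomial basis, which is free, and reduce it
modulo the label of the root. Then reduce each remainder modulo the labels of
the children. The degrees on one level sum to at most $n$, so each level costs
$O(n)$. For a polynomial transform we have $q=n$, and the factors $c_i$ cost at
most $n$ more.
\end{proof}

\section{Evaluation, division and multiplication of polynomials}\label{se:appl}

In this section $K=\C$. By Lemma~\ref{le:linearize}, the bounds for linear maps
hold, up to a factor~$3$, for circuits with multiplications and divisions too.

\subsection{Evaluation and interpolation}

\begin{corollary}\label{cor:classical}
Each of the following $n\times n$ matrices, as well as its inverse, has
complexity at least $(1-o(1))\,n\log n/\log\log n$:
\begin{enumerate}
\item the discrete Laguerre transform;
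\item the Vandermonde matrix $(x_i^j)$ of the zeros of $X^n-X-1$;
\item the Vandermonde matrix of algebraically independent numbers
$x_1,\dots,x_n$;
\item the Cauchy matrix $(1/(x_i-y_j))$ of $2n$ algebraically independent
numbers.
\end{enumerate}
For the discrete Hermite transform and its inverse, the bound holds with
$\frac12-o(1)$ in place of $1-o(1)$.
\end{corollary}

\begin{proof}
We use Theorem~\ref{main} and $\log n!=(1-o(1))\,n\log n$. In the first two
cases take $k=\Q$ and apply Theorem~\ref{th:groups}. In the third case let
$f=\prod_i(X-x_i)$, and let $k$ be generated over $\Q$ by the coefficients of
$f$. Then $G=S_n$. In the fourth case we also adjoin the $y_j$ to $k$, which
does not change $G$. The Cauchy matrix is then the polynomial transform with
\[
  p_j=\prod_{l\ne j}(X-y_l),\qquad c_i=\prod_l(x_i-y_l)^{-1}.
\]
Finally, the splitting field of $H_n$ contains that of $Q_n$, so
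$|G|\ge\lfloor n/2\rfloor!$ for large~$n$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item By~\eqref{eq:mu}, multiplying the columns by nonzero complex numbers
changes $\mu_k$ by at most $n$. The corollary therefore covers the orthogonal
normalizations of the Laguerre and Hermite transforms. All minors of these
matrices have absolute value at most~$1$, so Morgenstern's bound gives nothing
for them even with bounded coefficients.
\item For the three polynomials of Theorem~\ref{th:groups} one may take for $k$
the maximal solvable extension of $\Q$. The Galois group is then replaced by a
normal subgroup with solvable quotient, so an alternating group of degree $n$
or $\lfloor n/2\rfloor$ survives. The bounds thus remain valid when all
radicals, and hence DFTs of all lengths, are free.
\end{enumerate}
\end{remark}

\subsection{Simultaneous division with remainder}

For $q$ moduli of degree $d$, the remainder tree has about $\log q$ levels. We
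show that nearly all of this factor is needed, however large $d$ is and
whatever is precomputed from the moduli.

\begin{corollary}
Let $g_1,\dots,g_q$ be monic of degree $d$ with algebraically independent lower
coefficients, where $q\ge4$, and let $n=qd$. The linear map sending a
polynomial of degree less than $n$ to its remainders modulo $g_1,\dots,g_q$ has
complexity $\Omega(n\log q/\log\log q)$. So has its inverse, the Chinese
remainder map.
\end{corollary}

\begin{proof}
The zeros of $f=g_1\cdots g_q$ are algebraically independent. Over the field
$k$ generated by the coefficients of $f$ we therefore have $G=S_n$. The orbit
of $(g_1,\dots,g_q)$ corresponds to the set of ordered partitions of $[n]$ into
$q$ blocks of size $d$. There are at least $(q!)^d$ of them: split $[n]$ into
$d$ groups of size $q$ and distribute each group bijectively among the blocks.
Lemma~\ref{le:residue}, Proposition~\ref{pro:md} and~\eqref{eq:inv} give the
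lower bound $d\log(q!)/\lambda(q)$.
\end{proof}

\subsection{Multiplication modulo a polynomial}

Let $\mathrm{mult}_n$ denote the multiplication of the algebra
$\C[X]/(X^n-X-1)$ in the monomial basis. It is a bilinear map with coefficients
$0$ and $1$. Like cyclic convolution, it can be computed with $n$ products.

The DFT of any length $n$ has linear circuits of size
$O(n(\log n)^{1-\delta})$, with $\delta=10^{-13}$~\cite{oai26a}. Cyclic
convolution therefore has bilinear circuits of this size with $n$ products. For
$\mathrm{mult}_n$ we obtain the same size with $2n-1$ products: form the full
product by transforms of length $2n-1$, and reduce it with $O(n)$ additions.
The next theorem shows that no constant fraction of these products can be saved
at this size.

\begin{theorem}\label{th:bilinear}
Fix $0<\epsilon\le1$. A bilinear circuit over $\C$ that computes
$\mathrm{mult}_n$ with at most $(2-\epsilon)n$ products has size at least
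$(\epsilon-o(1))\,n\log n/\log\log n$.
\end{theorem}

Winograd~\cite{win77} showed that saving products below $2n-1$ requires a
factorization of the modulus over the field of constants. The next lemma is a
substitution argument in the same spirit. It says that a circuit with few
products must nearly evaluate its first argument at many zeros of the modulus.

\begin{lemma}\label{le:subst}
Let $f\in\C[X]$ be separable of degree $n$, and let $\mathcal A=\C[X]/(f)$.
Suppose that
\[
  ab=\sum_{\rho=1}^ru_\rho(a)\,v_\rho(b)\,w_\rho
  \qquad\text{for all }a,b\in\mathcal A,
\]
with linear forms $u_\rho,v_\rho$, elements $w_\rho\in\mathcal A$, and
$r\le2n-q$, where $q\ge1$. Then there are $q$ distinct zeros $z_1,\dots,z_q$ of
$f$ and a matrix $P\in\C^{q\times r}$ with at most $n$ nonzero entries such
that
\[
  a(z_l)=\sum_\rho P_{l\rho}\,u_\rho(a)
  \qquad\text{for all }a\in\mathcal A,\ l\in[q].
\]
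\end{lemma}

\begin{proof}
Taking $b=1$ shows that the $u_\rho$ have no common zero other than $a=0$. We
may thus assume that $u_1,\dots,u_n$ form a basis of the dual space. Let
$a_1,\dots,a_n\in\mathcal A$ be the dual basis.

The subspace $\mathcal B=\bigcap_{\rho>n}\ker v_\rho$ has dimension at least
$n-(r-n)\ge q$. For $b\in\mathcal B$ we have $a_ib=v_i(b)w_i$. Evaluation at a
zero $z$ of $f$ gives
\begin{equation}\label{eq:subst}
  a_i(z)\,b(z)=v_i(b)\,w_i(z)\qquad(b\in\mathcal B,\ i\in[n]).
\end{equation}
The evaluations at the zeros of $f$ span the dual of $\mathcal A$. Choose
$z_1,\dots,z_q$ so that their evaluations are linearly independent on
$\mathcal B$. If $a_i(z_l)\ne0$, then by~\eqref{eq:subst} the evaluation at
$z_l$ is a multiple of $v_i$ on $\mathcal B$. For each $i$ this can happen for
at most one $l$. The identity
\[
  a(z_l)=\sum_{i=1}^na_i(z_l)\,u_i(a)
\]
now provides the matrix $P$.
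\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bilinear}]
Let the circuit have size $S$, and put $q=\lceil\epsilon n\rceil$. The number
of products is an integer, so it is at most $2n-q$. Take $z_1,\dots,z_q$ from
Lemma~\ref{le:subst}, and let $A$ be the matrix of
$a\mapsto(a(z_1),\dots,a(z_q))$ in the monomial basis. The circuit computes all
the forms $u_\rho$, so~\eqref{eq:mu} gives $\mu_\Q(A)\le S+n$.

On the other hand, $A$ is a residue matrix for $(X-z_1,\dots,X-z_q)$. By
Theorem~\ref{th:groups}, the orbit of this tuple has $n!/(n-q)!\ge q!$
elements. Lemma~\ref{le:residue} and Proposition~\ref{pro:md} yield
\[
  S\ \ge\ \frac{\log q!}{\lambda(q)}-n
   \ =\ (\epsilon-o(1))\,\frac{n\log n}{\log\log n}. \qedhere
\]
\end{proof}

\section{Nodes from a finite set}\label{se:grid}

The lower bound on the total number of operations does not require irrational
nodes. For $x\in K^n$ write $V(x)=(x_i^j)_{1\le i\le n,\,0\le j<n}$. The
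characteristic of $K$ is arbitrary in this section.

\begin{theorem}\label{th:grid}
There is an absolute constant $n_0$ with the following property. If $n\ge n_0$
and $\Lambda\subseteq K$ is a finite set with $|\Lambda|\ge n^{\log n}$, then
\[
  \compl{V(x)}>\frac{n\log n}{5\log\log n}
\]
for all but a fraction $2^{-n}$ of the points $x\in\Lambda^n$. The same bound
on the exceptional set holds for $V(x)^{-1}$, where we disregard points with
repeated coordinates.
\end{theorem}

For example, $\Lambda$ may be the set of nonnegative integers with at most
$\lceil\log^2n\rceil$ bits, or a finite field with $2^{\lceil\log^2n\rceil}$
elements. The constants of the circuit are still arbitrary elements of $K$.

\subsection{Products of Vandermonde minors}

The following lemma takes over the role of the Galois group.

\begin{lemma}\label{le:vdm}
Let $m\ge1$, $2m\le n$ and $t=t(m)$. Consider the $2m\times n$ Vandermonde
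matrix whose nodes are $2m$ indeterminates. Among the products of $t$ of its
minors there are more than $(m/(t+1))^m$ that are linearly independent over $K$
and have degree less than $2mt$ in each indeterminate.
\end{lemma}

\begin{proof}
We have $2^{t-1}\le m<2^t$. Call the indeterminates $Y_1,Y_1',\dots,Y_m,Y_m'$,
and use the lexicographic order with $Y_m>Y_m'>\dots>Y_1>Y_1'$.

Let $\beta\in\{0,1\}^{m\times t}$ have exactly $\lfloor t/2\rfloor$ ones in each
row. Put $U_{ij}=Y_i$ if $\beta_{ij}=1$ and $U_{ij}=Y_i'$ otherwise. For
$j\in[t]$ consider the minor with the nodes $U_{1j},\dots,U_{mj}$ and the
exponents $2^{j-1},\dots,2^{j-1}+m-1$. These exponents are less than $2m$. Up
to sign, the minor equals
\[
  \prod_iU_{ij}^{\,2^{j-1}}\prod_{i'<i}(U_{ij}-U_{i'j}),
\]
so its leading monomial is $\prod_iU_{ij}^{\,2^{j-1}+i-1}$.

In the leading monomial of the product of these $t$ minors, the exponent of
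$Y_i$ is
\[
  (i-1)\lfloor t/2\rfloor+\sum_{j=1}^t\beta_{ij}2^{j-1}.
\]
This number determines row $i$ of $\beta$. Different matrices $\beta$ thus give
different leading monomials, and so linearly independent products. Their number
is
\[
  \binom{t}{\lfloor t/2\rfloor}^m\ \ge\ \Big(\frac{2^t}{t+1}\Big)^m
  \ >\ \Big(\frac m{t+1}\Big)^m. \qedhere
\]
\end{proof}

\subsection{Dense subsets of a grid}

We need the independence to persist on any subset of $\Lambda^n$ that is not
too sparse. This is a polynomial form of the Sauer--Shelah lemma~\cite{sau72}.

\begin{lemma}\label{le:dense}
Let $1\le\ell\le n$ and $D\ge1$ be integers, and let $P\subseteq\Lambda^n$
satisfy $|P|>2^nD^{n-\ell}|\Lambda|^{\ell}$. Then there is a set of $\ell$
variables such that no nonzero polynomial in these variables, of degree less
than $D$ in each, vanishes on $P$.
\end{lemma}

\begin{proof}
Fix a monomial order. Call a monomial \emph{standard} if it is not the leading
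monomial of a polynomial vanishing on $P$. The standard monomials form a basis
of the space of functions on $P$, so there are $|P|$ of them. Divisors of
standard monomials are standard. Since $\prod_{c\in\Lambda}(X_i-c)$ vanishes on
$P$, all exponents in a standard monomial are less than $|\Lambda|$.

At most $2^nD^{n-\ell}|\Lambda|^\ell$ monomials with exponents less than
$|\Lambda|$ have $n-\ell$ or more exponents less than $D$. Hence some standard
monomial has $\ell$ exponents that are at least $D$. Every monomial in the
corresponding $\ell$ variables with exponents less than $D$ divides it. These
monomials are therefore standard, and so linearly independent on $P$.
\end{proof}

\subsection{Counting networks}

\begin{proof}[Proof of Theorem~\ref{th:grid}]
Put
\[
  S=\Big\lfloor\frac{n\log n}{5\log\log n}\Big\rfloor,\qquad
  m=\lfloor n/4\rfloor,\qquad t=t(m),\qquad D=2mt.
\]
For large $n$ we have $D\le n^2\le|\Lambda|$. Pad a circuit of size at most $S$
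to exactly $S$ instructions, and replace each of its constants by a separate
parameter. By counting the choices of instructions and outputs, we see that at
most
\begin{equation}\label{eq:count}
  \big(3(n+S+1)^2\big)^S(n+S+1)^n=2^{o(n\log^2n)}
\end{equation}
networks arise. Fix one of them, and let $P$ be the set of $x\in\Lambda^n$ for
which it realizes $V(x)$.

For each $x\in P$ choose parameter values $\tau(x)$ that realize $V(x)$. By
Lemma~\ref{le:affine}, each product of $t$ minors of $V(x)$ is given on $P$ by
a fixed polynomial in $\tau(x)$, of degree at most $t$ in each parameter. As
functions on $P$, these products therefore span a $K$-space of dimension at
most $(t+1)^S$.

Suppose that $|P|>2^nD^{n-2m}|\Lambda|^{2m}$. Apply Lemma~\ref{le:dense} with
$\ell=2m$, and then Lemma~\ref{le:vdm} to the corresponding $2m$ rows. The
products supplied by Lemma~\ref{le:vdm} remain linearly independent on $P$.
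Hence
\[
  S\log(t+1)\ \ge\ m\log\frac m{t+1}.
\]
The left side is $(\frac15+o(1))\,n\log n$ and the right side is
$(\frac14-o(1))\,n\log n$, which is impossible for large~$n$. Since
$n-2m\ge n/2$, we conclude that
\[
  \frac{|P|}{|\Lambda|^n}\ \le\ 2^n\Big(\frac D{|\Lambda|}\Big)^{n/2}
  \ \le\ 2^{-(\frac12-o(1))\,n\log^2n}.
\]
Summing over the networks counted in~\eqref{eq:count} gives an exceptional
fraction below $2^{-n}$. None of the estimates depends on $K$ or $\Lambda$.

For the inverse, let $P$ be the set of points with distinct coordinates for
which the network realizes $V(x)^{-1}$. By~\eqref{eq:jacobi}, the span of the
products of $t$ minors of $V(x)^{-1}$ arises from the span for $V(x)$ by
multiplication with the nowhere vanishing function $(\det V(x))^{-t}$. The two
spans have the same dimension, and the argument goes through unchanged.
\end{proof}

\end{document}
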